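\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\euc}{\mathfrak{e}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\e}{\varepsilon}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\be}{\mathbf{e}}
\numberwithin{equation}{section}

\begin{document}

\title{Every smooth, strongly convex norm is the continuum limit of periodically-distributed defects}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
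We prove that in dimension $d\ge3$ every smooth, strongly convex norm is exactly the homogenized limit (the stable norm) of a periodic, conformally Euclidean metric. The conformal factor can be taken of class $C^\alpha$ for any $\alpha<\max\{2,d-3\}$, and constant outside a set of arbitrarily small volume fraction. This solves the realization problem for effective fronts for all symmetric bodies with smooth, positively curved boundary. In particular, already in dimension three there are non-flat tori, with continuously differentiable metrics, whose stable norm is Euclidean.
\end{abstract}

\tableofcontents

\section{Introduction}

A body containing defects of vacancy type can be described by a metric $\g=\phi\cdot\euc$, where $\euc$ is the Euclidean metric of $\R^d$, and $\phi<1$ in the defects and $\phi=1$ elsewhere. Kupferman, Maor and Rosenthal \cite{KMR} proved that if the defects are small balls with Poisson centers, then the distance functions converge to a Riemannian limit. Their identification of the limit rests on rotation invariance, and they asked what happens without it. They proposed Finsler metrics as possible limits, and conjectured that defects placed on a grid have a non-Riemannian limit.

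The limit of a periodic metric is a norm, called its \emph{stable norm}. The general question is therefore which norms are stable norms of Riemannian tori. The same question arises in the homogenization of the equation $u_t+a(x/\e)|Du|=0$, where the unit ball of the stable norm is called the \emph{effective front}. Jing, Tran and Yu \cite{JTY} asked whether, for $d\ge3$, every centrally symmetric convex body is the effective front of a continuous periodic $a$; see also \cite[Questions 1 and 4]{TY}.

In the plane there are strong restrictions. By a theorem of Bangert \cite{Ban}, the stable norm of a $C^2$ metric on $\T^2$ has corners unless the metric is flat. A further restriction holds even for continuous metrics \cite{TY}. For $d\ge3$, Hedlund's example \cite{Hed} was generalized in \cite{BB,Jot,JTY} to show that every symmetric polytope with rational vertices occurs. Hence every norm can be approximated (see also \cite{BBF}). This gives no exact result, because the approximating metrics do not converge uniformly. We know of no example in the literature of a non-flat Riemannian torus whose stable norm is smooth.

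The Euclidean norm is a case of special interest. A torus with the stable norm of a flat torus is known to be flat if $d=2$ \cite{Ban}, if it also has the same volume \cite{BI}, or if its metric is close to the flat one \cite{MNS}. See \cite{FLS} for further discussion, and \cite{MNS,Ngu} for recent non-rigidity results for the stable norm in codimension one.

In this paper we show that for $d\ge 3$ there is no restriction at all on smooth, strongly convex limits. Every such norm is realized exactly, by a single locally isotropic periodic metric. The corresponding statement for stationary first passage percolation, where no periodicity or continuity constrains the medium, is due to H\"aggstr\"om and Meester \cite{HM}.

Section~\ref{sec:setting} describes the setting and states the results, and Section~\ref{sec:sketch} outlines the argument. The proofs occupy Sections~\ref{sec:symbolic}--\ref{sec:proof}.

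\section{Setting and main results}\label{sec:setting}

\subsection{Overview of the results and discussion}

Informally, Theorem~\ref{thm:main} says the following.
\begin{quote}
\emph{Let $d\ge3$ and let $N$ be a smooth, strongly convex norm on $\R^d$. There is a periodic distribution of defects of vacancy type, occupying an arbitrarily small fraction of the body, whose continuum limit is a constant multiple of $N$.}
\end{quote}

\subsubsection{Finsler limits and Riemannian limits}

Although the microscopic metric is isotropic at every point, the limit can be any smooth Finsler norm. It can also be Euclidean. Thus periodicity alone does not force a non-Riemannian limit, and a Riemannian limit does not imply that the microstructure is flat. Our defects are not balls or cubes: $\phi$ varies continuously near a finite graph. The theorem therefore says nothing about the particular arrays mentioned in \cite{KMR}, but it shows that the conjecture made there does not extend to general periodic profiles.

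\subsubsection{Regularity}

For $d=3,4,5$ our metrics are of class $C^{1,\beta}$, for any prescribed $\beta<1$. For $d\ge6$ they can be taken $C^2$, so that the geodesic flow is defined, and Bangert's theorem fails in its own regularity class. Some hypothesis on $N$ is needed. Burago, Ivanov and Kleiner \cite{BIK} proved that the unit ball of the stable norm of a $C^3$ metric has no vertex at a point with rationally independent coordinates.

\subsubsection{Open questions}

\begin{enumerate}
\item Is the threshold $\alpha=2$ sharp for $d=3$? That is, must a $C^2$ metric on $\T^3$ with a smooth stable norm be flat?
\item In high dimension, is every smooth, strongly convex norm the stable norm of a $C^\infty$ metric? Our construction gives only finite smoothness.
\end{enumerate}

\subsection{Periodic setting}

Let $\phi:\R^d\to(0,\infty)$ be continuous and $\Z^d$-periodic, and let $\dist_\phi$ be the distance function of $\phi\cdot\euc$. The stable norm is
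\[
\|v\|_\phi=\lim_{t\to\infty}\frac{\dist_\phi(0,tv)}{t}.
\]
By a theorem of Burago \cite{Bur}, there is a constant $C=C(\phi)$ such that
\begin{equation}\label{eq:burago}
\big|\dist_\phi(x,y)-\|x-y\|_\phi\big|\le C\qquad\text{for all }x,y\in\R^d .
\end{equation}
For $R>0$ we denote by $\dist_R$ and $\nu_R$ the distance function and the volume measure of $\g_R=\phi(Rx)\cdot\euc$.

A \emph{Minkowski norm} is a norm $N$ such that, away from the origin, $N^2$ is $C^\infty$ and has positive-definite Hessian. Equivalently, its unit sphere is smooth and positively curved. The dual norm $N_*$ is then also a Minkowski norm.

\subsection{Notation and definitions}

\begin{itemize}
\item $\T^d=\R^d/\Z^d$. The standard basis vectors are $\be_i$, and $t_+=\max\{t,0\}$.
\item For non-integer $\alpha$, $C^\alpha$ is the H\"older space $C^{\lfloor\alpha\rfloor,\alpha-\lfloor\alpha\rfloor}$.
\item $\Sigma=\{p:N_*(p)=1\}$ and $G=\frac12(N_*^2-1)$.
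\item For a cube $Q$, $tQ$ is the concentric cube dilated by $t$.
\item The values of the positive constants $C,c$ may change between occurrences. They never depend on the level $j$, on a word or state, or on $p\in\Sigma$.
\end{itemize}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $d\ge3$, let $0<\alpha<\max\{2,d-3\}$, let $N$ be a Minkowski norm on $\R^d$, and let $\e>0$. For every sufficiently small $\eta>0$ there exists a $\Z^d$-periodic function $\phi:\R^d\to(0,1]$ of class $C^\alpha$ such that:
\begin{enumerate}
\item Exact realization: $\|v\|_\phi=\eta N(v)$ for every $v\in\R^d$.
\item Small defects: the set $\{\phi<1\}\subset\T^d$ has volume less than $\e$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
Let $d$ and $\alpha$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Continuum limit: for $\phi$ as above, $|\dist_R(x,y)-\eta N(x-y)|\le C/R$ for all $x,y$, while $\nu_R$ converges weakly to a multiple of Lebesgue measure with density at least $1-\e$.
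\item Effective fronts: every centrally symmetric convex body in $\R^d$ with smooth, positively curved boundary is the effective front of a positive periodic $a\in C^\alpha$.
\item Non-rigidity: there is a conformally Euclidean $C^\alpha$ metric on $\T^d$ whose stable norm is Euclidean and which is not isometric to a flat torus.
\end{enumerate}
\end{corollary}

\section{Sketch of the proof}\label{sec:sketch}

As in Hedlund's example, the metric is small only in a thin network of pipes. A finite graph produces a polytope, so our pipes must carry more information. Their cross-section contains a Cantor set, and the position of a curve in this Cantor set serves as a memory. The difficulty is that a curve may alter its memory by moving sideways. This is cheap when the states are close together, so there is room for only a few states.

\paragraph{Section~\ref{sec:symbolic}:}
We first find a model that needs very little memory. In each round, a curve is offered detours with homology $k$, for $k$ in a fixed finite set, at prices set by a clock. If the prices are distributed like $\psi(x)$ with $x$ uniform in $[0,1]$, then the best average gain against a covector $p$ is $\int_0^1(k\cdot p-\psi(x))_+\,dx$. This can be any convex function of $k\cdot p$ with slopes in $[0,1]$. One clock serves all the vectors $k$, and the direction of travel need not be remembered.

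A general $G$ is not a finite sum of such ridge functions. Locally, however, it is the upper envelope of a tree of such sums, and the position in the tree takes a negligible part of the memory. The clock is an adding machine in base $B$. We show that tampering with the $j$-th digit of the state gains at most $CjB^{-j}$.

\paragraph{Section~\ref{sec:network}:}
We realize the model by the gradient lines of a function $S$. In a cross-section of dimension $n$, the states of level $j$ can be placed almost $B^{-j/n}$ apart. In a $C^\alpha$ metric, crossing a gap of width $r$ can be made to cost $r^{1+\alpha/2}$, and lengths can vary across it by $r^\alpha$. This leads to the condition $\max\{\alpha,1+\alpha/2\}<n$. For $\alpha<2$ geodesics may branch, and $n=2$ suffices. For $\alpha>2$ we spend two dimensions on a horseshoe that encodes the choice of detours, which leaves $n=d-3$.

\paragraph{Section~\ref{sec:proof}:}
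We define the metric, and bound the lengths of all curves from below by one calibration for each $p\in\Sigma$.

\medskip
Several ingredients are classical. The passage from a thin network to the stable norm by calibrations follows \cite{JTY}. The realization of an adding machine by nested tubes goes back at least to \cite{BF}. The reflection used in the price sequence is a version of Davenport's symmetrization \cite{Dav}, and Lemma~\ref{lem:cohom} rests on Koksma's inequality for Riemann sums.

\section{The symbolic model}\label{sec:symbolic}

By increasing $\alpha$, we may assume that it is not an integer and that we are in one of two cases:
\[
\text{Case I: } 1<\alpha<2,\ \ n=2;\qquad\qquad \text{Case II: } 2<\alpha<d-3,\ \ n=d-3.
\]
Fix $\kappa$ and an integer $m\ge3$ with
\begin{equation}\label{eq:kappa}
\max\{\alpha,1+\alpha/2\}<\kappa<n,\qquad m\,\frac{n-\kappa}{2d}>2\kappa .
\end{equation}
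For a small parameter $\lambda>0$ set
\[
\theta=\lambda^\kappa,\quad B=\lceil2/\theta\rceil,\quad L=\lceil\lambda^{-(n-\kappa)/2d}\rceil,\quad A=\{0,\dots,B-1\}\times\{1,\dots,L\}^d .
\]
We always take $\lambda$ so small that $L^m\ge B^2$. Note also that
\begin{equation}\label{eq:count}
|A|=o(\lambda^{-n})\qquad\text{as }\lambda\to0 .
\end{equation}

A \emph{state} is a sequence $\omega\in\Omega=A^{\mathbb N}$, with letters $\omega_j=(\nu_j,\pi_j)$. We call $(\nu_j)$ the \emph{clock} and $\pi=(\pi_j)$ the \emph{address}. The map $T:\Omega\to\Omega$ fixes the address and adds one to $\nu_1$ modulo $B$, with carry to $\nu_2,\nu_3,\dots$. It induces a permutation of the words of each length, also denoted by $T$. We write $|w|$ for the length of a word, and $w^-$ for $w$ with its last letter deleted.

Let $\calH$ be the space of bounded $f:\Omega\to\R$ such that $|f(\omega)-f(\omega')|\le C\theta^j$ whenever $\omega$ and $\omega'$ share their first $j$ letters. Its norm is $\|f\|_\infty$ plus the best such $C$.

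\begin{proposition}\label{prop:symbolic}
Let $p_0\in\Sigma$, $v_0=\nabla G(p_0)$ and $\Sigma^+=\{p\in\Sigma:p\cdot v_0\ge0\}$. There is an integer $M$ such that, for every sufficiently small $\lambda$, there exist a neighborhood $\calO\subset\Sigma^+$ of $p_0$ in $\Sigma$, vectors $h_1,\dots,h_M\in\Z^d$, positive functions $\ell_1,\dots,\ell_M\in\calH$, and a bounded family $(U_p)_{p\in\Sigma^+}$ in $\calH$, with the following properties.
\begin{enumerate}
\item One of the coordinate functions $\pm x_i$ is positive on all the $h_a$.
\item For all $a$ and all $p\in\Sigma^+$,
\begin{equation}\label{eq:subaction}
-\tfrac12\ell_a\le p\cdot h_a+U_p\circ T-U_p\le\ell_a\qquad\text{on }\Omega .
\end{equation}
\item For every $p\in\calO$ there are $\omega\in\Omega$ and $a_0,a_1,\dots$ such that, for each $t\ge0$, the right inequality is an equality at $T^t\omega$ for $a=a_t$.
\end{enumerate}
\end{proposition}

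\subsection{Sums of ridge functions}

The convex cone generated by the matrices $k\otimes k$, $k\in\Z^d$, is dense in the cone of positive semi-definite matrices, so it contains all positive-definite ones. Apply this to $D^2G(p_0)$ minus a small multiple of $\sum k\otimes k$, the sum being over $\{0,\dots,m\}^d$. We obtain a finite set $\calK\subset\Z^d\setminus\{0\}$, containing $\{0,\dots,m\}^d\setminus\{0\}$, such that
\[
D^2G(p_0)=\sum_{k\in\calK}\gamma_k\,k\otimes k,\qquad\gamma_k>0 .
\]
The set $\calK$ does not depend on $\lambda$.

\begin{lemma}\label{lem:ridge}
Let $Q$ be a cube with center $q$ and side $\delta$, and let $P$ be a polynomial of degree at most $m$ with $|P|\le E$ on $Q$. There are smooth $g_k:\R\to\R$ such that $\Delta(p)=\sum_{k\in\calK}g_k(k\cdot p)$ satisfies
\[
\Delta=P\ \text{ on }2Q,\qquad\Delta\le P\ \text{ on }3Q,\qquad\Delta\le-E\ \text{ outside }3Q .
\]
Moreover, $g_k'(t)=0$ for $|t-k\cdot q|\ge C\delta$, and $|g_k^{(i)}|\le CE\delta^{-i}$ for $0\le i\le3$, where $C=C(d,m,\calK)$.
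\end{lemma}

\begin{proof}
We may assume that $q=0$ and $\delta=E=1$. For $1\le j\le m$, the powers $(k\cdot p)^j$, $k\in\calK$, span the homogeneous polynomials of degree $j$. Indeed, a functional annihilating them defines a polynomial in $k$ of degree $j$ that vanishes on $\{0,\dots,m\}^d$, and hence identically. Thus $P(p)=\sum_kP_k(k\cdot p)$ with polynomials $P_k$ having bounded coefficients.

Multiply each $P_k$ by a fixed compactly supported cutoff that equals one on $\{k\cdot p:p\in3Q\}$. The resulting sum equals $P$ on $3Q$, and is bounded on $\R^d$ by a constant $C'$. Now subtract $(C'+1)\sum_i\varphi(\be_i\cdot p)$, where $\varphi:\R\to[0,1]$ is smooth, vanishes on $[-1,1]$, and equals one outside $(-\frac32,\frac32)$.
\end{proof}

\begin{lemma}\label{lem:envelope}
For every sufficiently large $\Lambda$ there are a cube $Q_0$ centered at $p_0$, a vector $h_0\in\Z^d$, and, for every address $\pi$, a number $\ell^\pi$ and increasing functions $\psi_k^\pi\in C^2([0,1])$, such that
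\begin{equation}\label{eq:F}
F^\pi(p)=p\cdot h_0-\ell^\pi+\sum_{k\in\calK}\int_0^1\big(k\cdot p-\psi_k^\pi(x)\big)_+dx
\end{equation}
has the following properties.
\begin{enumerate}
\item[(a)] $F^\pi\le\Lambda G$ on $\R^d$. For each $p\in Q_0$ there is a $\pi$ with $F^\pi(p)=\Lambda G(p)$.
\item[(b)] $h_0-\Lambda v_0$, $\ell^\pi-\Lambda$ and $\psi^\pi_k$ are bounded independently of $\Lambda$ and $\pi$.
\item[(c)] With $C=C(\Lambda)$ we have $\|\psi_k^\pi\|_{C^2}\le C$. If $\pi$ and $\pi'$ share their first $j$ letters, then $|\ell^\pi-\ell^{\pi'}|+\|\psi_k^\pi-\psi_k^{\pi'}\|_\infty\le CL^{-mj}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Until the last paragraph, constants do not depend on $\Lambda$. Write $y=p-p_0$. Since $2\be_i\in\calK$ for all $i$, we can write
\[
\Lambda v_0=h_0+\sum_k\vartheta_kk,\qquad h_0\in\Z^d,\quad\vartheta_k\in[\tfrac14,\tfrac34].
\]
Let $J_k=\{t:0\le\vartheta_k+\Lambda\gamma_kt\le1\}$. Let $f_k$ be the convex function with $f_k(0)=0$ whose derivative is $\vartheta_k+\Lambda\gamma_kt$ on $J_k$, zero to the left of $J_k$, and one to its right. Put $F_{-1}(p)=y\cdot h_0+\sum_kf_k(k\cdot y)$. Then
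\[
F_{-1}(p)-\Lambda v_0\cdot y\le\min\big\{C|y|,\ \tfrac\Lambda2D^2G(p_0)(y,y)\big\}.
\]
By strong convexity, $G(p)\ge v_0\cdot y+c|y|^2$ for all $p$. Use the first bound for $|y|\ge C/\Lambda$, and the second with Taylor's formula for $|y|\le C/\Lambda$. This gives
\begin{equation}\label{eq:start}
F_{-1}\le\Lambda G+C\Lambda^{-2}\qquad\text{on }\R^d.
\end{equation}

Let $Q_0$ have side $\delta_0=c_0/\Lambda$, with $c_0$ a small constant. Then on $3Q_0$ the function $F_{-1}$ coincides with the second-order Taylor polynomial $P_{-1}$ of $\Lambda G$ at $p_0$. Repeated subdivision into $L^d$ equal cubes associates with each address a sequence of closed cubes $Q_0\supset Q_1\supset\cdots$ of sides $\delta_j=\delta_0L^{-j}$. We have $3Q_j\subset2Q_{j-1}$. Lowering the Taylor polynomial at the center of $Q_j$ by a constant gives a polynomial $P_j$ of degree at most $m$, depending only on $Q_j$, with
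\[
0\le\Lambda G-P_j\le C\Lambda\delta_j^{m+1}\qquad\text{on }3Q_j .
\]
Apply Lemma~\ref{lem:ridge} on $Q_j$ to $P_j-P_{j-1}$, with
\[
E_0=C\Lambda^{-2},\qquad E_j=C\Lambda\delta_{j-1}^{m+1}\quad(j\ge1).
\]
Call the result $\Delta_j$, and set $F_j=F_{j-1}+\Delta_j$.

By induction, $F_j=P_j$ on $2Q_j$ and $F_j\le\Lambda G$ on $\R^d$. Indeed, on $3Q_j$ we have $F_{j-1}=P_{j-1}$, so there $F_j\le P_j\le\Lambda G$. Outside $3Q_j$ we have $F_j\le F_{j-1}-E_j$, which suffices also for $j=0$ by \eqref{eq:start}. Hence $F^\pi=\lim_jF_j$ satisfies (a), with equality at the point $\bigcap_jQ_j$.

We have $F^\pi(p)=y\cdot h_0+\sum_kf_k^\pi(k\cdot y)$, where $f^\pi_k$ is $f_k$ plus a series of corrections. If $c_0$ is small, their derivatives are supported in $J_k$. The $i$-th derivative of the $j$-th correction is at most $CE_j\delta_j^{-i}$. These bounds are summable for $i\le3$, and for $i\le2$ the sum is bounded independently of $\Lambda$. For large $\Lambda$ it follows that $(f_k^\pi)''\ge\Lambda\gamma_k/2$ on $J_k$, so that $(f_k^\pi)'$ is a $C^2$ diffeomorphism of $J_k$ onto $[0,1]$. Let $\psi_k^\pi$ be its inverse plus $k\cdot p_0$. Then
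\[
f_k^\pi(k\cdot y)=f_k^\pi(\min J_k)+\int_0^1\big(k\cdot p-\psi_k^\pi(x)\big)_+dx,
\]
since both sides have the same derivative and agree when $k\cdot y\le\min J_k$. This is \eqref{eq:F}, with $\ell^\pi=p_0\cdot h_0-\sum_kf_k^\pi(\min J_k)$. Part (b) follows from $p_0\cdot v_0=1$ and $|J_k|\le C/\Lambda$.

Now fix $\Lambda$. The first $j$ letters of $\pi$ determine the corrections $0,\dots,j$, and the remaining ones sum to $O(L^{-mj})$ in $C^1$. Together with the bounds on the second and third derivatives, this gives (c).
\end{proof}

\subsection{The cohomological equation for the clock}

Let $X(\omega)=\sum_j\nu_jB^{-j}\in[0,1]$.

\begin{lemma}\label{lem:cohom}
Let $\Pi:[0,1]\to\R$ be Lipschitz, with $\Pi(0)=\Pi(1)$ and with $\Pi'$ of total variation at most $V$. There are functions $U_j[\Pi]$, $j\ge1$, linear in $\Pi$ and depending only on $\nu_1,\dots,\nu_j$, such that
\[
|U_j[\Pi]|\le\min\{VjB^{2-j},\ 2B^j\|\Pi\|_\infty\},
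\]
and such that $U[\Pi]=\sum_jU_j[\Pi]$ satisfies $U[\Pi]\circ T-U[\Pi]=\int_0^1\Pi-\Pi\circ X$.
\end{lemma}

\begin{proof}
Let $\Pi_j$ be the mean of $\Pi$ over the $B$-adic interval with digits $\nu_1,\dots,\nu_j$, and let $D_j=\Pi_j-\Pi_{j-1}$. Regard $D_j$ as a function of $t=\sum_{i\le j}\nu_iB^{i-1}$. The map $T$ acts by $t\mapsto t+1$ modulo $B^j$, and $D_j$ sums to zero over a period. Therefore $U_j=-\sum_{0\le t'<t}D_j(t')$ satisfies $U_j\circ T-U_j=-D_j$. The bound $2B^j\|\Pi\|_\infty$ is clear, and $\sum_jD_j=\Pi\circ X-\int_0^1\Pi$.

It remains to prove the other bound. The range $0\le t'<t$ splits into at most $jB$ blocks of the form $[qB^i,(q+1)B^i)$ with $0\le i<j$. On such a block the first $i$ digits take all values, and the others are fixed. The sum of $D_j$ over the block is thus the difference between the means of
\[
\Phi(y)=\sum_{0\le l<B^i}\Pi(y+lB^{-i}),\qquad y\in[0,B^{-i}],
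\]
over two nested intervals of length at most $B^{1-j}$. Now $B^{-i}\Phi'(y)$ is a Riemann sum for $\int_0^1\Pi'=0$, with error at most $B^{-i}V$. Hence $|\Phi'|\le V$, and each block contributes at most $VB^{1-j}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:symbolic}}

Let $M=2^{|\calK|}$, and identify the indices $a$ with the subsets of $\calK$. Let $\Theta_0(x)=1-|2x-1|$ be the tent map. For a state $\omega$ with address $\pi$ define
\[
h_a=h_0+\sum_{k\in a}k,\qquad\ell_a(\omega)=\ell^\pi+\sum_{k\in a}\psi_k^\pi\big(\Theta_0(X(\omega))\big),
\]
and
\[
\Pi_p^\pi(x)=\sum_{k\in\calK}\big(k\cdot p-\psi_k^\pi(\Theta_0(x))\big)_+,\qquad U_p(\omega)=U[\Pi_p^\pi](\omega).
\]
Lemma~\ref{lem:cohom} applies with $V$ independent of $p$ and $\pi$, because $\psi_k^\pi$ is monotone and bounded in $C^2$. Since $T$ fixes the address and $\Theta_0$ preserves Lebesgue measure,
\[
\max_a\big(p\cdot h_a-\ell_a\big)+U_p\circ T-U_p=p\cdot h_0-\ell^\pi+\int_0^1\Pi_p^\pi=F^\pi(p).
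\]
As $G=0$ on $\Sigma$, Lemma~\ref{lem:envelope}(a) gives the right inequality in \eqref{eq:subaction}. It also gives Part 3, with $\calO=Q_0\cap\Sigma$, which lies in $\Sigma^+$ for large $\Lambda$.

By Lemma~\ref{lem:envelope}(b), we have $h_a=\Lambda v_0+O(1)$, $\ell_a=\Lambda+O(1)$ and $U_p\circ T-U_p=O(1)$, uniformly in $\Lambda$. Fixing $\Lambda$ large gives Part 1, the positivity of $\ell_a$, and the left inequality in \eqref{eq:subaction}.

Finally, let $\omega$ and $\omega'$ share their first $j\ge1$ letters. By Lemma~\ref{lem:envelope}(c), $|\ell_a(\omega)-\ell_a(\omega')|\le CB^{-j}$ and $\|\Pi_p^\pi-\Pi_p^{\pi'}\|_\infty\le CB^{-2j}$. Using the second bound of Lemma~\ref{lem:cohom} for $i\le j$ and the first for $i>j$, we get
\[
|U_p(\omega)-U_p(\omega')|\le C\sum_{i\le j}B^iB^{-2j}+C\sum_{i>j}iB^{-i}\le CjB^{-j}\le C\theta^j .
\]
The first bound also shows that $U_p$ is uniformly bounded. \qed

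\section{Networks}\label{sec:network}

Let $M$ and $h_a$ be as in Proposition~\ref{prop:symbolic}. We use coordinates $x=(z,s)\in\R^{d-1}\times\R$, where the \emph{height} $s$ is the coordinate function from Part 1 of that proposition. Thus $H_a=s(h_a)$ is a positive integer.

The network will be an open set $\calN\subset\T^d$. Its lift to $\R^d$ is the union of the lattice translates of a bounded set $\calP$. The set $\calP$ has $M$ horizontal \emph{entrance} discs $D_a$ and $M$ \emph{exit} discs $D_a+h_a$, and its translates overlap only in such discs. It is a vertical cylinder just above each entrance, and also just below each exit. The cylinder below the exit $a$ is denoted by $\calT_a$.

\begin{proposition}\label{prop:network}
Let $\lambda$ be sufficiently small, depending on $M$, $d$, $\alpha$ and $\kappa$. There is a finite union $\Gamma\subset\T^d$ of Lipschitz arcs, every neighborhood of which contains a network as above, equipped with $S\in C^1(\calP)$ and with smooth functions $\chi_w:\calP\to[0,1]$, indexed by the non-empty words, such that:
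\begin{enumerate}
\item[(N1)] $|\nabla S|$ is of class $C^\alpha$ and lies between two positive constants. We have $S=s$ in each $\calT_a$ and near the entrances.
\item[(N2)] The functions $\chi_w$ with $|w|=j$ have disjoint supports, and for $j\ge2$ we have $\chi_{w^-}=1$ on the support of $\chi_w$. Moreover,
\[
|\nabla\chi_w|\le C\lambda^{-j},\qquad|\nabla\chi_w\cdot\nabla S|\le C2^j .
\]
\item[(N3)] In each $\calT_a$ and near the entrances, $\chi_w$ does not depend on $s$, and $|\nabla^i\chi_w|\le C_i\lambda^{-i|w|}$. For $x\in D_a$ we have $\chi_w(x+h_a)=\chi_{Tw}(x)$.
\item[(N4)] For every $\omega\in\Omega$ and every sequence $a_0,a_1,\dots$ there is a curve in $\R^d$, called a \emph{strand}, which is a concatenation of lattice translates of arcs in $\calP$. The arc number $t$ runs from an entrance to the exit $a_t$, in the direction of $\nabla S$. Along it, $\chi_w=1$ for every prefix $w$ of $T^t\omega$. All strands project into one compact subset of $\calN$.
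\end{enumerate}
\end{proposition}

\subsection{Bends}

Fix a smooth non-decreasing function $\beta$ that equals $0$ on $(-\infty,\frac13]$ and $1$ on $[\frac23,\infty)$. Fix also a smooth $\chi:[0,\infty)\to[0,1]$ that equals one on $[0,1]$ and is supported in $[0,2)$. A \emph{bend} with displacement $\xi\in\R^{d-1}$ and duration $\tau$ is a curve
\[
t\mapsto(c(t),t),\qquad c(t)=c(t_0)+\beta\Big(\frac{t-t_0}\tau\Big)\xi,\qquad t\in[t_0,t_0+\tau].
\]
Let $O(t)$ be the rotation in the plane spanned by $\xi$ and the vertical that takes the vertical direction to the tangent direction. A thin tube around the bend has \emph{normal coordinates}
\[
(t,y)\mapsto(c(t),t)+O(t)(y,0),\qquad y\in\R^{d-1}.
\]
The vector $O'(t)(y,0)$ is parallel to the tangent. Hence the curves $y=\text{const}$ are orthogonal to the discs $t=\text{const}$, that is, they are the gradient lines of $t$. They enter at $c(t_0)+y$ and leave at $c(t_0)+\xi+y$. So \emph{the gradient flow of $t$ transports the cross-section by a translation}. The same holds for any concatenation of bends and vertical segments.

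\begin{lemma}\label{lem:bend}
Suppose that $|\xi|\le C_0r$ and that $\mu=r/\tau$ is sufficiently small, depending on $C_0$. There is a smooth function $S$ on the slab $t_0\le s\le t_0+\tau$ that equals $t$ on the tube $|y|\le2r$, and equals $s$ both where $|z-c(s)|\ge5r$ and near the top and bottom of the slab. It satisfies
\[
|\nabla(S-s)|\le C\mu,\qquad\big|\nabla^i(|\nabla S|-1)\big|\le C_i\,\tau^{-2}|\xi|\,r^{1-i}\quad(i\ge0).
\]
\end{lemma}

\begin{proof}
The coordinate $t$ solves $s-t+(z-c(t))\cdot c'(t)=0$. Put $\bar s=(s-t_0)/\tau$, $\bar t=(t-t_0)/\tau$, $\bar z=(z-c(t_0))/r$ and $\bar\xi=\xi/r$. The equation becomes
\[
\bar t=\bar s+\mu^2\beta'(\bar t)\,\big(\bar z-\beta(\bar t)\bar\xi\big)\cdot\bar\xi .
\]
For bounded $\bar z$ and small $\mu$ it has a unique solution, and $\bar t-\bar s$ is $O(\mu^2|\bar\xi|)$ together with all its derivatives in $(\bar z,\bar s)$. Also $\bar t=\bar s$ near $\bar s=0,1$. The tube lies in $\{|\bar z-\beta(\bar s)\bar\xi|\le3\}$. Multiply $\bar t-\bar s$ by a cutoff that equals one on this set and is supported in $\{|\bar z-\beta(\bar s)\bar\xi|<5\}$. Call the product $\Xi$, and set $S=s+\tau\Xi$. Then
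\[
|\nabla S|^2=(1+\partial_{\bar s}\Xi)^2+\mu^{-2}|\nabla_{\bar z}\Xi|^2=1+O(\mu^2|\bar\xi|),
\]
with the same bound for derivatives in the rescaled variables. Each derivative in the original variables costs at most a factor $1/r$.
\end{proof}

We shall repeatedly use the fact that a locally finite family of disjoint closed balls does not disconnect $\R^l$, $l\ge2$, or an open ball containing them. A point can therefore be moved around such obstacles along a polygonal path. We realize a polygonal path by a succession of bends.

\subsection{The pipes}

Set $\Theta=200M$ and $e_a^+=30a\,\be_1\in\R^{d-1}$. Set $e_a^-=e_a^+$ in Case I, and $e_a^-=30a\,\be_2$ in Case II. Fix $r_*>0$ so small that $\Theta r_*<1/10$ and that bends with displacement $r_*e^\pm_a$ and duration $1/10$ have slope at most one.

We first join $(r_*e_a^+,\frac15)$ to $h_a+(r_*e_a^-,-\frac15)$ by an \emph{outer arc}. For each $a$ and each integer $0<i<H_a$, let this arc be vertical for $|s-i|\le\frac15$. Choose the positions of these vertical pieces to be distinct modulo $\Z^{d-1}$, and at distance at least $\frac14$ from $\Z^{d-1}$. In the slab $\frac15\le s\le\frac45$ of the torus we must then move finitely many distinct points of $\T^{d-1}$ to distinct targets, with prescribed total displacements. We move them one at a time, first to unoccupied intermediate positions and then to their targets, avoiding all the other points. The outer arcs are now concatenations of bends and vertical segments, and they project to disjoint embedded arcs in $\T^d$.

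Let $\Gamma$ consist of the outer arcs, the segment $\{0\}\times[-\frac1{10},\frac1{10}]$, the bends from $0$ to $r_*e_a^+$ over $\frac1{10}\le s\le\frac15$, and the bends from $r_*e_a^-$ to $0$ over $-\frac15\le s\le-\frac1{10}$.

Let $r_0\ll r_*$ and $r_j=r_0\lambda^j$. The \emph{junction} is the cylinder $\{|z|<2\Theta r_0,\ |s|<\frac1{10}\}$. In the last two families of bends, replace the endpoint $0$ by $r_0e_a^+$ and $r_0e_a^-$ respectively. At each height these bends are at least $30r_0$ apart. The \emph{pipes} are the tubes $|y|<2r_0$ around these bends and around the outer arcs. For small $r_0$ they are embedded and disjoint in $\T^d$. We let $\calP$ be the union of the junction and the pipes. Its entrances are at height $-\frac15$, and its exits are the far ends of the outer pipes. The network lies within distance $Cr_0$ of $\Gamma$.

In the pipes we set $S=t$. In the junction we shall define points $z_w$, and arrange that $S=s$ near the top and bottom. On the discs where the pipes are attached we shall have, for $|w|=j$,
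\begin{equation}\label{eq:ports}
\chi_w=\chi\Big(\frac{|y-z_w|}{r_j}\Big)\ \text{ at the bottom},\qquad\chi_w=\chi\Big(\frac{|y-z_{Tw}|}{r_j}\Big)\ \text{ at the top}.
\end{equation}
In Case II, $y$ is replaced here by its last $n$ components. We define $\chi_w$ along the pipes by the same formulas, in normal coordinates. This gives (N3), and it extends (N1) and (N2) from the junction to the pipes.

In both cases the upper half of the junction is divided into \emph{stages}. Stage $j\ge1$ is the slab $s_j\le s\le s_{j-1}$, where $s_j=2^{-j}/10$. Thus the deep stages come first.

\subsection{The junction in Case I}

By \eqref{eq:count}, for small $\lambda$ there are points $b_\iota\in\R^{d-1}$, $\iota\in A$, with $|b_\iota|\le\frac12$ and mutual distances at least $5\Theta\lambda$. We also assume that $2\Theta\lambda<\frac12$. For $|w|=j$ let $z_w=\sum_{i\le j}r_{i-1}b_{w_i}$, and define $z_\omega$ by the infinite sum. Call the ball of radius $\Theta r_j$ around $z_w$ the \emph{territory} of $w$. The doubled territories of the words of length $j$ are disjoint, and that of $w$ lies within distance $r_{j-1}$ of $z_{w^-}$.

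In the upper half, the arc with state $\omega$ heading for the exit $a$ will be located at height $s_j$ at the point
\begin{equation}\label{eq:positions}
\sum_{i\le j}r_{i-1}b_{\omega_i}+r_je_a^++\sum_{i>j}r_{i-1}b_{(T\omega)_i}.
\end{equation}
This tends to $z_\omega$ as $j\to\infty$, and equals $r_0e_a^++z_{T\omega}$ for $j=0$. Group these points into \emph{bundles} $(w,a)$, according to the prefix $w$ of $\omega$ of length $j$. The bundle $(w,a)$ lies within distance $r_j$ of its center $z_w+r_je_a^+$. To pass from height $s_j$ to height $s_{j-1}$, we must translate it so that its center moves
\[
\text{from}\quad z_{w^-}+r_{j-1}\big(b_{w_j}+\lambda e_a^+\big)\qquad\text{to}\quad z_{w^-}+r_{j-1}\big(e_a^++b_{(Tw)_j}\big).
\]
Fix $w^-$, and measure positions from $z_{w^-}$ in units of $r_{j-1}$. The map $w_j\mapsto(Tw)_j$ is one of two permutations of $A$, according to whether there is a carry. All the initial and final centers are at least $30\lambda$ apart, and lie in the ball of radius $\Theta/2+1$. We move the centers one at a time along polygonal paths in the ball of radius $\Theta-1$, keeping a distance greater than $10\lambda$ from the other centers. Only two such motions are needed for all $j$ and $w^-$, so the number of straight moves is bounded.

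Divide Stage $j$ into equal slabs. In the first, let $S=s$. In each of the others, perform at most one straight move in each territory of order $j-1$, by a bend, and define $S$ by Lemma~\ref{lem:bend} with $r=r_j$. Here $\tau\ge c2^{-j}$, $|\xi|\le Cr_j$ and $\mu\le Cr_0(2\lambda)^j$, so the lemma applies for all $j$ if $r_0$ is small. We have $S=s$ outside the territories of order $j-1$, and also within distance $2r_j$ of the centers at rest. The gradient flow of $S$ therefore translates the ball of radius $2r_j$ around each center as required.

The contribution of Stage $j$ to $|\nabla S|-1$ is smooth, supported inside the stage, and has $C^\alpha$ norm at most $C4^jr_j^{2-\alpha}\le C(4\lambda^{2-\alpha})^j$. This is summable for small $\lambda$. Also $\nabla(S-s)\to0$ as $s\to0$. Thus (N1) holds in the upper half.

Let $|w|=j$. For $0\le s\le s_j$ put $\chi_w=\chi(|z-z_w|/\Theta r_j)$. In the first slab of Stage $j$, interpolate, with a rescaled copy of $\beta$ as weight, from this function to
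\[
\sum_a\chi\big(|z-z_w-r_je_a^+|/r_j\big).
\]
From there on, let $\chi_w$ be constant along the gradient lines of $S$. At the top this gives \eqref{eq:ports}.

We check (N2). Below $s_j$, the function $S$ differs from $s$ only inside the territories of order $j$, where $\nabla\chi_w=0$. So $\nabla\chi_w\cdot\nabla S$ vanishes except in the interpolation slab, where it is $O(2^j)$. The bound on $|\nabla\chi_w|$ holds because the normal coordinates are uniformly bi-Lipschitz and each bend acts by a translation.

Up to height $s_{j-1}$, the support of $\chi_w$ lies in the territory of $w^-$, where $\chi_{w^-}=1$. At height $s_{j-1}$ it lies within distance $r_{j-1}$ of the points $z_{w^-}+r_{j-1}e_a^+$, where both functions interpolated by $\chi_{w^-}$ equal one. After that interpolation, $\chi_w$ and $\chi_{w^-}$ are transported together. The supports of words with the same parent are disjoint, since their doubled territories are disjoint and the moving centers stay $10r_j$ apart. For other pairs of words, disjointness follows by induction on $j$.

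The lower half of the junction is the mirror image of the same construction, with $T$ replaced by the identity and with the sign of $S$ reversed. An arc with state $\omega$ then comes from any entrance to the point $(z_\omega,0)$, and continues through the points \eqref{eq:positions} to any exit. It leaves with normal coordinate $z_{T\omega}$, which is the entrance position of the state $T\omega$. This proves (N4), and Proposition~\ref{prop:network} in Case I.

\subsection{The junction in Case II}

Write $z=(z_1,z_2,z')$ with $z'\in\R^n$. The upper half of the junction applies $T$, and there $S$ depends only on $(z',s)$. The lower half selects the exit, and there $S$ depends only on $(z_1,z_2,s)$.

\paragraph{The upper half.}
To gain smoothness, we spread each carry over many rounds. By \eqref{eq:count}, for small $\lambda$ there are $|A|+1$ points in the ball of radius $\frac14$ in $\R^n$, at mutual distances at least $30\lambda$. Using one of them as a spare position, we find piecewise linear paths $b_\iota(\sigma)$, $\sigma\in[0,1]$, $\iota\in A$, with the following properties. They stay in the ball of radius $\frac12$ and more than $10\lambda$ apart, only one of them moves at a time, and $b_\iota(1)=b_{\iota+1}(0)$. Here $\iota+1$ is obtained by adding one to the clock digit, modulo $B$.

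For $|w|=j-1$ let $\sigma(w)=B^{1-j}\sum_{i<j}\nu_iB^{i-1}\in[0,1)$. Starting from $z_\emptyset=0$, define
\[
z_{w\iota}=z_w+r_{j-1}b_\iota(\sigma(w)).
\]
Whether or not the carry reaches the letter $\iota$, we have
\begin{equation}\label{eq:slow}
z_{T(w\iota)}-z_{Tw}=r_{j-1}b_\iota\big(\sigma(w)+B^{1-j}\big).
\end{equation}
In Stage $j$, for each $w$ with $|w|=j-1$, let the centers $z_w+r_{j-1}b_\iota(\sigma)$ run through $\sigma(w)\le\sigma\le\sigma(w)+B^{1-j}$. This takes a bounded number of straight moves, each of length at most $Cr_jB^{-j}$. Define $S$ by Lemma~\ref{lem:bend} in $\R^n\times\R$, with $r=r_j$ and $\tau\ge c2^{-j}$. The contribution of Stage $j$ to $|\nabla S|-1$ has $C^\alpha$ norm at most $C(4\lambda^{2-\alpha}/B)^j$. This is summable for small $\lambda$, since $B\ge\lambda^{-\alpha}$.

For $|w|=j$, let $\chi_w=\chi(|z'-z_w|/r_j)$ at all heights $s\le s_j$, including the lower half. Above $s_j$, let $\chi_w$ be constant along the gradient lines of $S$. The deeper stages modify $S$ only within distance $r_j$ of the centers of order $j$. Hence $\nabla\chi_w\cdot\nabla S=0$ throughout the junction, and (N2) follows as in Case I. By \eqref{eq:slow}, Stages $j,\dots,1$ carry $z_w$ to $z_{Tw}$, which gives \eqref{eq:ports}. They carry $z_\omega=\lim z_{\omega_1\cdots\omega_j}$ to $z_{T\omega}$.

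\paragraph{The lower half.}
Let $\beta_0(s)=\beta(10s+1)$, and choose $K_0$ with $(30M+1)e^{-K_0}<\frac14$. For $-\frac1{10}\le s\le0$ set
\[
S=s+\tfrac12K_0\,\beta_0'(s)\,(z_1^2-z_2^2).
\]
This function is smooth and $\partial_sS=1+O(r_0^2)$ in the junction, so (N1) holds. Its gradient lines keep $z'$ fixed. Measure $(z_1,z_2)$ in units of $r_0$. As $r_0\to0$, the transit map of the gradient lines tends locally uniformly to $(z_1,z_2)\mapsto(e^{K_0}z_1,e^{-K_0}z_2)$.

Let $Y_a^\pm$ be the closed unit squares centered at $e_a^\pm$. A \emph{crossing} of a square is a path in it that joins its left and right sides. A crossing of $Y_a^-$ has a subpath along which $z_1$ runs from $0$ to $(30M+1)e^{-K_0}$ without leaving this range. For small $r_0$, the gradient lines through this subpath stay in $|z|\le\Theta r_0$. Its image lies in $|z_2|<\frac12$, and has $z_1$ running from about $0$ to about $30M+1$. So the image contains a crossing of every $Y_b^+$.

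The upper half does not change $(z_1,z_2)$, and the pipes lead from $Y_b^+$ to $Y_b^-$ by a translation. Any sequence $a_0,a_1,\dots$ thus determines nested compact subpaths of an initial crossing, and a common point of these subpaths takes the exits $a_0,a_1,\dots$ in order. Starting it with $z'=z_\omega$ gives a strand. In the pipes, strands satisfy $|y|^2\le\frac32r_0^2$, so they all stay in a compact subset of the network. This proves (N4) and completes the proof of Proposition~\ref{prop:network}. \qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\paragraph{Step I: Placing the networks.}
For each $p_0\in\Sigma$ take $M$ from Proposition~\ref{prop:symbolic}. Then choose $\lambda$ so small that Propositions~\ref{prop:symbolic} and \ref{prop:network} apply and $2\theta\le\lambda^\alpha$. Finitely many of the resulting neighborhoods $\calO$ cover $\Sigma$.

The corresponding sets $\Gamma$ are finite unions of Lipschitz arcs. Since $d\ge3$, the difference set of any two of them has measure zero, so after generic translations they are pairwise disjoint. Choose the networks to be pairwise disjoint, with total volume less than $\e$. Let $Z\subset\T^d$ be the closure of the union of all strands. It is a compact subset of the union of the networks.

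We use the regularized distance \cite[Chapter VI, Theorem 2]{Ste}, whose construction respects periodicity. This is a function comparable to $\dist(\cdot,Z)$ and smooth off $Z$, whose derivatives of order $i$ are $O(\dist(\cdot,Z)^{1-i})$. Here $\dist$ is the Euclidean distance. Let $W$ be its power of order $\alpha$. Then $W\in C^\alpha(\T^d)$, $W=0$ on $Z$, and $W\ge c\dist(\cdot,Z)^\alpha$.

In Steps II and III we work in one network.

\paragraph{Step II: Extending functions of the state.}
For $f\in\calH$, let $f_w$ be the mean of $f$ over the states with prefix $w$, for the uniform product measure. Define on $\calP$
\[
\hat f=f_\emptyset+\sum_{|w|\ge1}(f_w-f_{w^-})\chi_w .
\]
Since $|f_w-f_{w^-}|\le C\theta^{|w|}$ and $\theta<\lambda^\alpha<\lambda$, the function $\hat f$ is $C^1$, and by (N3) it is $C^\alpha$ in each $\calT_a$. By the nesting in (N2), $\hat f(x)$ is an average of $f$ with respect to a probability measure that depends only on $x$. So $f\mapsto\hat f$ preserves constants and inequalities. If $\chi_w(x)=1$ for all prefixes $w$ of $\omega$, then $\hat f(x)=f(\omega)$. Since $(f\circ T)_w=f_{Tw}$, (N3) gives
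\begin{equation}\label{eq:match}
\widehat{f\circ T}(x+h_a)=\hat f(x),\qquad x\in D_a .
\end{equation}

We claim that for $f$ in a bounded subset of $\calH$,
\begin{equation}\label{eq:error}
|\nabla\hat f|^2+|\nabla\hat f\cdot\nabla S|\le CW .
\end{equation}
Fix $x$. If all the $\nabla\chi_w(x)$ vanish, then so does the left-hand side. Otherwise $0<\chi_w(x)<1$ for some $w$, of length $j$ say. By (N2), this is the only word with $\nabla\chi_w(x)\ne0$, and the left-hand side is at most
\[
C(\theta/\lambda)^{2j}+C(2\theta)^j\le C\lambda^{\alpha j},
\]
where we used $2\kappa-2>\alpha$ from \eqref{eq:kappa}. By (N3), the sum $\sum_{|w'|=j+1}\chi_{w'}$ is a well-defined function on $\calN$. It equals one on $Z\cap\calN$, it vanishes at $x$, and its gradient is at most $C\lambda^{-j}$. As $Z$ has positive distance from the boundary of $\calN$, it follows that $\dist(x,Z)\ge c\lambda^j$. This proves \eqref{eq:error}.

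\paragraph{Step III: The metric and the calibrations in a network.}
Choose $c_*>0$ such that $4c_*H_a\le\min\ell_a$ for all $a$. Let $\beta_a(s)$ be a rescaled copy of $\beta$ that rises from $0$ to $1$ in $\calT_a$, extended by zero to the rest of $\calP$. For $p\in\Sigma^+$ define
\[
V_{p,a}=p\cdot h_a+U_p\circ T-U_p-c_*H_a .
\]
These functions are bounded in $\calH$, and \eqref{eq:subaction} gives $|V_{p,a}|\le\ell_a-c_*H_a$. On $\calP$ set
\[
\rho_0=c_*|\nabla S|+\sum_a\beta_a'\,(\hat\ell_a-c_*H_a),\qquad
\tilde u_p=c_*S+\widehat{U_p}+\sum_a\beta_a\widehat{V_{p,a}} .
\]
Near the entrances and exits, $\rho_0=c_*$. So $\rho_0$ is a $C^\alpha$ function on $\calN$, with a positive lower bound. By \eqref{eq:match}, $\tilde u_p(x+h_a)=\tilde u_p(x)+p\cdot h_a$ for $x\in D_a$. Near these discs $\tilde u_p$ is $c_*s$ plus a function of $z$. Hence $\tilde u_p$ extends to a $C^1$ function on the lift of $\calN$, with $\tilde u_p-p\cdot x$ periodic.

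Outside the cylinders $\calT_a$, \eqref{eq:error} gives
\[
|\nabla\tilde u_p|^2=c_*^2|\nabla S|^2+2c_*\nabla S\cdot\nabla\widehat{U_p}+|\nabla\widehat{U_p}|^2\le\rho_0^2+CW .
\]
In $\calT_a$ we have $S=s$, and the extended functions do not depend on $s$. Since $|\widehat{V_{p,a}}|\le\hat\ell_a-c_*H_a$,
\[
|\nabla\tilde u_p|^2=\big(c_*+\beta_a'\widehat{V_{p,a}}\big)^2+\big|\nabla\widehat{U_p}+\beta_a\nabla\widehat{V_{p,a}}\big|^2\le\rho_0^2+CW .
\]
Thus there is a constant $C_1$, independent of $p$, such that
\begin{equation}\label{eq:local}
|\nabla\tilde u_p|\le\rho_1:=\rho_0+C_1W .
\end{equation}
For $p\in\Sigma\setminus\Sigma^+$ we have $-p\in\Sigma^+$, and we set $\tilde u_p=-\tilde u_{-p}$. Then \eqref{eq:local} holds for all $p\in\Sigma$.

\paragraph{Step IV: The metric outside the networks.}
We now have $\rho_1$ and $\tilde u_p$ on all the networks. Choose smooth cutoffs $\zeta$ and $\zeta'$ with values in $[0,1]$, compactly supported in the union of the networks, with $\zeta=1$ on $Z$ and $\zeta'=1$ near the support of $\zeta$. Define on $\R^d$
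\[
u_p=p\cdot x+\zeta'\,(\tilde u_p-p\cdot x),\qquad\rho=\zeta\rho_1+(1-\zeta)K .
\]
Here $K$ is any constant that exceeds $\rho_1$ on the support of $\zeta$, and exceeds $\sup_{p\in\Sigma}\|\nabla u_p\|_\infty$, which is finite. The function $\rho$ is periodic and of class $C^\alpha$. It satisfies $0<\rho\le K$, with $\rho=K$ outside the networks and $\rho=\rho_0$ on $Z$. By \eqref{eq:local} and the choice of $K$,
\begin{equation}\label{eq:global}
|\nabla u_p|\le\rho\quad\text{on }\R^d,\qquad\text{for every }p\in\Sigma .
\end{equation}

\paragraph{Step V: The stable norm.}
Let $\|\cdot\|$ be the stable norm of $\rho^2\cdot\euc$, and let $\|\cdot\|_*$ be its dual. Fix $p\in\Sigma$. By \eqref{eq:global}, every curve from $x$ to $y$ has length at least $u_p(y)-u_p(x)=p\cdot(y-x)+O(1)$. Hence $p\cdot v\le\|v\|$ for all $v$, that is, $\|p\|_*\le1$.

For the reverse inequality, choose a network whose set $\calO$ contains $p$. Take $\omega$ and $(a_t)$ from Part 3 of Proposition~\ref{prop:symbolic}, and consider the corresponding strand. Its arc number $t$ follows $\nabla S$, and $S$ increases along it by $H_{a_t}$. On this arc $\rho=\rho_0$ and $\hat\ell_{a_t}=\ell_{a_t}(T^t\omega)$. Its length is therefore
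\[
c_*H_{a_t}+\big(\ell_{a_t}(T^t\omega)-c_*H_{a_t}\big)=p\cdot h_{a_t}+U_p(T^{t+1}\omega)-U_p(T^t\omega).
\]
Let $v_t=\sum_{i<t}h_{a_i}$. The first $t$ arcs have displacement $v_t+O(1)$ and total length $p\cdot v_t+O(1)$, which tends to infinity. By \eqref{eq:burago}, $\|v_t\|\le p\cdot v_t+O(1)$. Hence $\|p\|_*\ge1$.

Thus $\|\cdot\|_*=1$ on $\Sigma$, so $\|\cdot\|_*=N_*$ and $\|\cdot\|=N$. Since $K$ can be any sufficiently large number, the theorem follows with $\eta=1/K$ and $\phi=\rho^2/K^2$. \qed

\subsection{Proof of Corollary~\ref{cor:main}}

Since $\dist_R(x,y)=R^{-1}\dist_\phi(Rx,Ry)$, the first claim of Part 1 follows from \eqref{eq:burago}. The measures $\nu_R$ converge weakly to Lebesgue measure multiplied by $\int_{\T^d}\phi^{d/2}\ge1-\e$.

The effective front of $a$ is the unit ball of the stable norm of $a^{-2}\cdot\euc$. For Part 2, let $N$ be the norm whose unit ball is the given body, and take $a=\eta\phi^{-1/2}$.

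For Part 3, take $N=|\cdot|$, $\e=\frac12$ and $\eta<\frac12$. A flat torus whose stable norm is $\eta|\cdot|$ with respect to the lattice $\Z^d$ has volume $\eta^d$. The torus $(\T^d,\phi\cdot\euc)$ has volume at least $\frac12$, so it is not flat. \qed

\end{document}
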